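\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[paper=a4paper,left=3cm,right=3cm,top=3cm,bottom=2.3cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sv}{\mathsf{v}}

\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
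\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\SB}{SB}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Irrational moduli spaces of vector bundles over every curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $\M_C(r,L)$ be the moduli space of semistable vector bundles of rank $r$ and determinant $L$ on a
  smooth complex projective curve $C$ of genus at least $2$. Let $m \geq 5$, and let $p$ be a prime exceeding a bound
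  that depends only on $m$. We show that $\M_C(r,L)$ is not retract rational if $p^m$ is the exact power of $p$
  in $\gcd(r,\deg L)$. This holds for every curve, including those of genus $2$.
  In rank $p^m$ with trivial determinant, the moduli space is not stably birational to any variety of smaller
  dimension. The same is true of the $\SL_{p^m}$-character varieties of nonabelian free groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g \geq 2$ over $\CC$. The semistable vector bundles on $C$ of rank
$r \geq 2$ and determinant $L$ have a coarse \emph{moduli space} $\M_C(r,L)$, which is a unirational variety of dimension
$(r^2-1)(g-1)$. The question whether it is rational goes back to work of Tyurin in the 1960s, see \cite{tyurin}.

What is known about this question depends on the integer $h = \gcd(r, \deg L)$:
\begin{itemize}
 \item If $h = 1$, then $\M_C(r,L)$ is rational. King and Schofield \cite{KS} proved this after partial results of
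  Newstead \cite{newstead} and others. For arbitrary $h$, they showed that $\M_C(r,L)$ is birational to
  the product of $\M_C(h,\calO_C)$ with a projective space; see also \cite{hoffmann}.
 \item If $h > 1$, then the stable locus carries a nonzero Brauer class $\beta_C$. For $g = 2$,
  Narasimhan and Ramanan \cite{NR} found that nevertheless
  \begin{equation*}
    \M_C(2,\calO_C) \cong \PP^3.
  \end{equation*}
  Hoffmann and Reede \cite{HR} recovered the Jacobian of $C$ from the birational type of the pair $(\PP^3,\beta_C)$,
  using the ramification of $\beta_C$. But the Brauer group does not obstruct the rationality of the moduli space itself:
  it vanishes for every desingularization of $\M_C(r,L)$, see \cite{BHH}.
  We know of no published example in which $\M_C(r,L)$ is irrational.
\end{itemize}

In this paper we show that the \emph{wild} ramification of $\beta_C$, at a valuation of mixed characteristic, does
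obstruct rationality. For suitable ranks it does so for all curves at once.
Recall that a variety is \emph{retract rational} if some dense open subset is a retract of an open subset of an
affine space. Rational and stably rational varieties have this property.

\begin{thm} \label{thm:A}
  For each $m \geq 5$ there is a number $p_0(m)$ such that the following holds for all primes $p \geq p_0(m)$.
  For every curve $C$ of genus $g \geq 2$, the moduli space
  \begin{equation*}
    \M_C(p^m, \calO_C)
  \end{equation*}
  is not retract rational, and it is not stably birational to a variety of smaller dimension.
  In particular, it is neither stably rational nor birationally ruled.
\end{thm}
\begin{thm} \label{thm:B}
  With $m$ and $p$ as above, suppose that $p^m$ is the exact power of $p$ dividing $\gcd(r,\deg L)$.
  Then $\M_C(r,L)$ is not retract rational, for every curve $C$ of genus $g \geq 2$.
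\end{thm}
\begin{thm} \label{thm:C}
  With $m$ and $p$ as above, $n = p^m$ and $g \geq 2$, the character variety
  \begin{equation*}
    \SL_n^g /\!\!/ \SL_n
  \end{equation*}
  of the free group of rank $g$ is not retract rational, and it is not stably birational to a variety of smaller dimension.
\end{thm}
These are proved as Theorem \ref{thm:moduli}, Theorem \ref{thm:gcd} and Corollary \ref{cor:character}.
The bound $p_0(m)$ depends neither on the curve nor on its genus. We have not computed it.
Our method gives no information when $h$ is squarefree, so it does not decide the case of rank $2$.

The strategy descends from Koll\'ar's degenerations to varieties in characteristic $p$ that are not separably uniruled
\cite{kollar}, which Totaro \cite{totaro} applied to stable rationality. We combine it with the specialization of
$R$-equivalence at the generic point, for which compare \cite{CTP} and \cite[Section 3.3]{A1}.
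Since the curve is arbitrary, we cannot degenerate it. Instead we use bundles that are $p$-adically close to the trivial
one, and that are twisted by a division algebra with purely inseparable residue field $R$. In the case of $\SL_n^g$ they
correspond to elements of reduced norm $1$ in a valued division algebra, as in Platonov's work \cite{platonov}.
Commutators define a Poisson bracket on $R$, and the division algebra is a quantization of $R$ similar to those of
Bezrukavnikov and Kaledin \cite{BK}. We choose the algebra so that its Hamiltonian vector fields span a foliation which
is \emph{not} closed under $p$-th powers. The field extension $R$ then nearly determines the bracket, and the bracket determines
the reduced trace. Along a rational curve, the trace therefore has small degree, whereas the condition on the determinant
forces it to have large degree.

Section \ref{sec:criterion} contains the criterion for irrationality, and Section \ref{sec:algebra} the division algebra.
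The valuation is constructed in Section \ref{sec:formal}, and the degrees are estimated in Section \ref{sec:heights}.
Vector bundles return in Section \ref{sec:moduli}.

\section{Valuations and an obstruction to retract rationality} \label{sec:criterion}

Fix a prime $p$. Let $K$ be an algebraically closed, spherically complete valued field of characteristic $0$ with
$|K^*| = \mathbb{R}_{>0}$, whose residue field $k$ has characteristic $p$. We embed $\CC$ into $K$ as an abstract field.
It suffices to prove our theorems after base change to $K$.

We write $\calO_F$ for the valuation ring of a valued field $F \supseteq K$, and $\calO = \calO_K$.
The maximal ideal of any such ring is denoted by $\fm$.

\begin{defi}
  A finitely generated field extension $\kappa$ of $k$ is \emph{rigid} if every $k$-embedding
  $\kappa \to \kappa(s)$ which makes $\kappa(s)$ a separable extension has its image in $\kappa$.
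\end{defi}

\begin{prop} \label{prop:criterion}
  Let $Z$ be a variety of dimension $N > 0$ over $K$. Suppose that the absolute value of $K$ extends to $F = K(Z)$
  with a rigid residue field $\kappa$ of transcendence degree $N$ over $k$. Then $Z$ is neither retract rational nor stably
  birational to a variety of smaller dimension.
\end{prop}
\begin{proof}
  Otherwise the identity of $Z$ is a composition of rational maps
  \begin{equation*}
    i \colon Z \dashrightarrow Y \times \Aff^b \qquad\text{and}\qquad r \colon Y \times \Aff^b \dashrightarrow Z
  \end{equation*}
  with $\dim Y < N$. Let $(y,a)$ be the image under $i$ of the generic point in $Z(F)$. Choose $c \in \Aff^b(K)$ such
  that $r$ is defined at $(y,c)$. The rational curve
  $s \mapsto r(y, (a+sc)/(1+s))$ passes through the generic point at $s = 0$, and through a proper closed subset of $Z$ at
  $s = \infty$. It defines a $K$-embedding $\phi \colon F \to F(s)$ such that $\phi(f)$ has value $f$ at $s=0$ for all $f$,
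  and $\phi(f_0)$ vanishes at $s = \infty$ for some $f_0 \neq 0$.

  Choose $t_1, \dots, t_l \in \calO_F$ whose residues generate $\kappa$, the first $N$ residues being algebraically independent.
  Our absolute value is one of the finitely many extensions to $F$ of the Gauss norm on $K(t_1,\dots,t_N)$.
  By weak approximation, we may assume that each other extension is $>1$ on some $t_i$.
  Let $|\cdot|_\rho$ be the Gauss norm of radius $\rho$ on $F(s)$, and put
  \begin{equation*}
    \mu(\rho) = \max\nolimits_i |\phi(t_i) - t_i|_\rho.
  \end{equation*}
  If $\mu(\rho) \leq 1$ and the residues of $\phi(t_1), \dots, \phi(t_N)$ are algebraically independent, then
  $\phi$ is an isometry for $|\cdot|_\rho$. This applies whenever $\mu(\rho) < 1$.
  As $|\phi(f_0)|_\rho \to 0$ for $\rho \to \infty$, we cannot have $\mu(\rho) < 1$ for all $\rho$.
  Since $\mu$ is continuous and tends to $0$ with $\rho$, there is a least $\rho$ with $\mu(\rho) = 1$.
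  Rescale $s$ so that $\rho = 1$.

  The residues of the $\phi(t_i) - t_i$ in $\kappa(s)$ are not all zero. They vanish at $s = 0$, since the order of
  a nonzero residue at $0$ is the left derivative of $\log|\cdot|_\rho$ with respect to $\log \rho$.
  So $\phi$ is still an isometry, and it induces an embedding $\kappa \to \kappa[s]_{(s)}$ which is the identity modulo $s$.
  Such an embedding preserves $p$-independence, so it makes $\kappa(s)$ separable. Its image is not contained in $\kappa$,
  a contradiction.
\end{proof}

\section{A division algebra and an associated Poisson bracket} \label{sec:algebra}

From now on, $m \geq 5$ and $p \geq 10m$. Let $\zeta \in K$ be a primitive $p^2$-th root of unity, and put
\begin{equation*}
  n = p^m, \quad e = m-1, \quad d = 2e+1, \quad \hbar = \zeta - 1, \quad \varpi = \hbar^{1/5}, \quad
  \delta = n \hbar^{-e(p-1)^2}.
\end{equation*}
Then $|p| = |\hbar|^{p(p-1)}$, and $|\delta| = |p|^{1+e/p}$ lies between $|p|^{6/5}$ and $|p|$.
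The function $\psi(\rho) = \max(|p|\rho, \rho^p)$ controls the effect of $p$-th powers on congruences. Its iterates satisfy
\begin{equation} \label{eq:psi}
  \psi^a(|\varpi|) \leq |p|^{a - 9/5} \quad\text{for } a \geq 1, \qquad\text{and hence}\qquad
  \psi^m(|\varpi|) < |\hbar\delta|.
\end{equation}

Let $F_0$ be the completion of $K(a_1,\dots,a_e,b_0,\dots,b_e)$ for the Gauss norm, with residue field $\kappa_0$.
Let $A_0 = A^{(1)} \otimes \dots \otimes A^{(e)}$ be the product of the symbol algebras over $F_0$ given by
\begin{align*}
  A^{(1)}&: & \sx_1^{p^2} &= a_1, & \sz^{p^2} &= b_0^p(1 + \hbar^{p(p-1)} b_1), & \sz\sx_1 &= \zeta \sx_1 \sz,\\
  A^{(i)}&: & \sx_i^{p} &= a_i, & \sv_i^{p} &= 1 + \hbar^{p(p-1)} b_i, & \sv_i\sx_i &= \zeta^p \sx_i \sv_i \qquad (i \geq 2).
\end{align*}
It has degree $n$. Put $\sv_1 = \sz^p/b_0$, and $\sy_i = (\sv_i - 1)/\hbar^{p-1}$ for all $i$.
Let $\Lambda_0$ be the $\calO_{F_0}$-algebra generated by the $\sx_i$, the $\sy_i$ and $\sz$. Expanding the relations gives
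\begin{equation} \label{eq:relations}
  \sy_i^p \equiv b_i, \quad \sz^p \equiv b_0 \pmod{\hbar^{p-1}}, \qquad
  [\sy_i,\sx_i] \equiv \hbar \sx_i, \quad [\sz,\sx_1] \equiv \hbar \sx_1 \sz \pmod{\hbar^2}.
\end{equation}
All other pairs of generators commute. So $\Lambda_0$ is free on the monomials $\sx^\alpha \sy^\beta \sz^\gamma$
with $\alpha_1 < p^2$ and all other exponents $<p$, and $\Lambda_0/\hbar$ is commutative. The reduction
\begin{equation*}
  R_0 = \Lambda_0/\fm\Lambda_0 = \kappa_0(x_1,\dots,x_e,y_1,\dots,y_e,z)
\end{equation*}
is a purely inseparable field extension of $\kappa_0$ of degree $n^2$, so $A_0$ is a division algebra.

The operation $\hbar^{-1}[\,,\,]$ induces a Poisson bracket on $R_0$. The commuting derivations
\begin{equation*}
  \xi_i = x_i \partial_{x_i}, \qquad \rho = z\partial_z, \qquad \eta_1 = \partial_{y_1} + \rho, \qquad
  \eta_i = \partial_{y_i} \quad (i \geq 2)
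\end{equation*}
form a basis of $\Der_{\kappa_0} R_0$. The Poisson bivector and the Hamiltonian fields $H_f = \{f,\cdot\}$ are
\begin{equation*}
  \pi = \sum\nolimits_i \eta_i \wedge \xi_i \qquad\text{and}\qquad H_f = \sum\nolimits_i \big( \eta_i(f)\xi_i - \xi_i(f)\eta_i \big).
\end{equation*}
The only basis monomials with nonzero reduced trace are the $\sy^\beta$, and $\Trd(\sy^\beta) = n(-\hbar^{1-p})^{|\beta|}$.
Therefore $\delta^{-1}\Trd$ is integral on $\Lambda_0$. Its reduction
\begin{equation*}
  \tr \colon R_0 \longrightarrow \kappa_0
\end{equation*}
extracts the coefficient of $(y_1 \cdots y_e)^{p-1}$.

Let $E$ be any complete algebraically closed extension of $F_0$, and put $\Lambda = \Lambda_0 \otimes \calO_E$.

\begin{lemma} \label{lem:norm}
  There is a linear form $\chi \colon \Lambda \to \calO_E$, which is a ring homomorphism modulo $\varpi$, such that
  $\Nrd \equiv \chi^n \pmod \delta$ as polynomials on $\Lambda$. Both $\Nrd$ and $\chi^n$ induce multiplicative polynomial laws
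  $\Lambda/\hbar \to \calO_E/\hbar\delta$.
\end{lemma}
\begin{proof}
  Let $n_i$ be the degree of $A^{(i)}$. This algebra acts on $E[X]/(X^{n_i}-1)$: up to scalar units, $\sx_i$ acts as
  multiplication by $X$, while $\sz$ and $\sv_i$ act as the substitutions $X \mapsto \zeta X$ and $X \mapsto \zeta^p X$.
  The scalar for $\sv_i$ is $\equiv 1$ modulo $\hbar^{p-1}$. On the lattice $\calO_E[(X-1)/\varpi]$, these three operators
  are congruent to the identity modulo $\varpi$, $\hbar/\varpi$ and $\hbar^p/\varpi$, respectively.
  So $\sx_i$, $\sy_i$ and $\sz$ act by integral matrices which are scalar modulo $\varpi$. Let $\chi_i$ be a diagonal matrix
  entry, and put $\chi = \bigotimes \chi_i$.

  Let $w = \bigotimes w_i$ be a word in the basis monomials, and let $\lambda = \prod \lambda_i$ be the product of the values of
  $\chi$ on its letters, so that $w_i \equiv \lambda_i \pmod \varpi$. We claim that
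  \begin{equation} \label{eq:word}
    |\Trd(w^l) - n\lambda^l| \leq |l\delta| \qquad \text{for all } l \geq 1.
  \end{equation}
  This is clear if $p \nmid l$. Suppose that $|l| = |p|^a$ with $a \geq 1$. The reduced trace of $A^{(i)}$ is divisible by
  $\hbar^{p-1}$ on integral elements, and $\Trd(v^p) \equiv \Trd(v)^p \pmod p$. Hence $p$ divides $\Trd(w_i^l)$. Moreover,
  $|\Trd(w_i^l) - n_i\lambda_i^l| \leq |p|^{a-9/5}$ by \eqref{eq:psi}. Replacing the factors $\Trd(w_i^l)$ by $n_i \lambda_i^l$
  one at a time, we bound the left side of \eqref{eq:word} by $|p|^{a - 9/5 + e-1} \leq |p|^{a+6/5}$. This proves the claim.

  Now let $x$ be the linear combination of the basis monomials with indeterminate coefficients. Expand $x^j$, and group the words
  into orbits under cyclic permutation. An orbit of size $j/l$ consists of $l$-th powers, so \eqref{eq:word} shows that
  $\Trd(x^j) \equiv n\chi(x)^j \pmod{j\delta}$. Since $\Nrd(1-tx) = \exp(-\sum_j t^j \Trd(x^j)/j)$ and $|\delta| < |p|$, we get
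  $\Nrd(1-tx) \equiv (1-t\chi(x))^n \pmod \delta$.

  Finally, $(a + \varpi b)^n \equiv a^n \pmod{\hbar\delta}$ by \eqref{eq:psi}. This gives the last assertion for $\chi^n$.
  It follows for $\Nrd$, which differs from $\chi^n$ by $\delta$ times an integral polynomial.
\end{proof}

\begin{defi}
  A \emph{form} of $R_0$ is a field extension $R/\kappa$, with a Poisson bivector $\pi$ and a linear form $\tr \colon R \to \kappa$,
  which becomes isomorphic to $(R_0,\pi,\tr)$ over some common extension of $\kappa$ and $\kappa_0$.
  We put $R' = \kappa R^p$, so that $[R':\kappa] = p$ and $[R:R'] = p^d$.
\end{defi}

\begin{lemma} \label{lem:identities}
  Let $R/\kappa$ be a form of $R_0$. Let $\tau$ generate $R'/\kappa$, put $\partial = d/d\tau$, and let $t_1,\dots,t_d$ be a
  $p$-basis of $R/R'$. There is a generator $\Theta$ of $\bigwedge^d \Der_\kappa R$ such that for all $f \in R$:
  \begin{enumerate}[\upshape (i)]
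   \item $H_f^p \wedge \pi^e = \partial(f^p)\, \Theta$.
   \item $H_f^{p^2} \wedge \pi^e = b\, \Theta$ with $b \in R'$, and the coefficient of $\tau^{p-1}$ in $b$ is $\partial(f^p)^p$.
   \item $\tr(f)$ is the coefficient of $(\tau t_1 \cdots t_d)^{p-1}$ in
    $f \cdot \langle \Theta, dt_1 \wedge \dots \wedge dt_d \rangle^{p-1}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Since (i) determines $\Theta$, we may extend scalars, and thus work in a scalar extension of $R_0$.
  Write $[f]_t$ for the coefficient of $\prod t_i^{p-1}$ in $f$. If $t$ and $t'$ are two $p$-bases with Jacobian determinant
  $J = \det(\partial t'/\partial t)$, then $[fJ]_t = [f]_{t'} J^p$, by the coordinate independence of the Cartier operator.
  This rule, applied to $R/R'$ and to $R'/\kappa$, shows that the three statements do not depend on $t$ or $\tau$.
  So we take $t = (x,y,z)$ and $\tau = x_1^p$. We claim that
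  \begin{equation} \label{eq:restricted}
    H_f^p = -\tau \partial(f^p)\rho + H_{f'} \qquad\text{for some } f'.
  \end{equation}
  By Jacobson's formula, it suffices to treat the residue $f$ of a monomial $\sx^\alpha w$, where $w$ is a monomial in $\sy$ and $\sz$.
  We have $(\sx^\alpha w)^p = \sx^{p\alpha} \prod_{j<p} \sigma^j(w)$, where $\sigma$ is an automorphism of the commutative ring
  $\calO_{F_0}[\sy,\sz]$ with $\sigma \equiv 1 \pmod \hbar$. Acting on units, $(\sigma-1)^j$ takes values $\equiv 1 \pmod{\hbar^j}$.
  Since $\sum_{j<p}\sigma^j \equiv p + (\sigma-1)^{p-1}$ modulo $p(\sigma-1)$, the product is congruent to $w^p$ modulo $\hbar^{p-1}$.
  By \eqref{eq:relations}, we get
  \begin{equation*}
    (\sx^\alpha w)^p = c\,\sx_1^{p\alpha_1} + \hbar^{p-1} w' \qquad\text{with } c \in \calO_{F_0}, \ w' \in \Lambda_0.
  \end{equation*}
  Apply $\hbar^{-p}\mathrm{ad}$ to this equation. As $\mathrm{ad}(v^p) \equiv \mathrm{ad}(v)^p \pmod p$, and
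  $\hbar^{-p}\mathrm{ad}(\sx_1^p)$ is integral with reduction $-\tau\rho$, we obtain \eqref{eq:restricted}.

  Thus (i) holds with $\Theta = -\tau\rho \wedge \pi^e$. The Hamiltonian fields form an ideal among the Poisson derivations, and
  $\rho^p = \rho$. So Jacobson's formula applied to \eqref{eq:restricted} gives (ii) with
  $b = \tau^{p-1}\partial(f^p)^p + \partial(f'^p)$. Finally, $\langle \Theta, dt \rangle = \pm e!\, \tau z x_1 \cdots x_e$, which gives (iii).
\end{proof}

Put $\bar R = R_0 \otimes \bar\kappa_0$ for an algebraic closure $\bar\kappa_0$. Rescaling the $x_i$ and $z$, and translating the $y_i$,
does not change the formula for $\pi$. We may therefore write
\begin{equation*}
  \bar R = \bar\kappa_0[x,y,z]/(x_1^{p^2}-1,\ x_2^p-1, \dots, x_e^p-1,\ y_1^p, \dots, y_e^p,\ z^p-1).
\end{equation*}
The ideal $I = \{f : f^p = 0\}$ has quotient $\bar R/I = \bar\kappa_0[x_1]/(x_1^p-1)$. For $f \in \bar\kappa_0[x_1]$, we have
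\begin{equation} \label{eq:modI}
  H_{fy_i} \equiv f\xi_i \quad (i \geq 1), \qquad H_{f(x_i-1)} \equiv -f\eta_i \quad (i \geq 2) \pmod I.
\end{equation}

\begin{lemma} \label{lem:aut}
  The group $\Aut(\bar R,\pi)$ has dimension at most $n^2-1$.
\end{lemma}
\begin{proof}
  A derivation $c\rho + \sum(\alpha_i\xi_i - \beta_i\eta_i)$ preserves $\pi$ if and only if $c$ is a $0$-cocycle and
  $(\alpha,\beta)$ is a $1$-cocycle in the Koszul complex of the $2e$ operators $(\eta,\xi)$ on $\bar R$. This complex is a tensor
  product of $2e$ two-term complexes. Kernel and cokernel have dimension $p$ for the factor given by $\xi_1$, and dimension $1$ for
  the others. So $\dim H^0 = p$ and $\dim H^1 = 2ep$, and the Poisson derivations form a space of dimension $n^2 + 2ep$.

  Every automorphism preserves $I$ and the maximal ideal. It also preserves the kernel of $\pi$, which is generated by the closed form
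  $\gamma = dz/z - dy_1$. So it multiplies $\gamma$ by a unit in $H^0 = \bar\kappa_0[x_1^p]$, and all derivations kill this unit. In view of the identity
  \begin{equation*}
    \gamma(W^p) - W^{p-1}(\gamma(W)) = (W(z)/z)^p
  \end{equation*}
  for derivations $W$, it therefore preserves the space $\mathcal{E} = \{W : W(z) \in I\}$.

  Hence the Lie algebra of the \emph{reduced} automorphism group preserves $I$, the maximal ideal and $\mathcal{E}$. Suppose that it contains the Poisson derivation
  \begin{equation*}
    V = \sum\nolimits_{i \geq 1} H_{f_iy_i} + \sum\nolimits_{i \geq 2} H_{g_i(x_i-1)} + g_1\eta_1 + c\rho,
  \end{equation*}
  where $c$ is a scalar and the $f_i$, $g_i$ are polynomials of degree $<p$ in $x_1$. By \eqref{eq:modI}, $V(I) \subseteq I$ forces all of these
  except $f_1$ to vanish. Then $V(z) = -\xi_1(f_1)y_1z$, so $[V,\partial_{y_1}] \in \mathcal{E}$ forces $f_1$ to be constant.
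  As $V$ preserves the maximal ideal, $f_1 = 0$. This Lie algebra thus has codimension at least $2ep+1$ among the Poisson derivations.
\end{proof}

\begin{lemma} \label{lem:generate}
  There is a constant $c$, depending only on $m$, such that for general $(u_1,u_2) \in (\bar R/\bar\kappa_0)^2$ the algebra $\bar R$
  is spanned by the monomials of degree at most $c\sqrt p$ in the elements
  \begin{equation*}
    v_j = H_{u_1}^j(u_2), \qquad 1 \leq j \leq 4d+1.
  \end{equation*}
\end{lemma}
\begin{proof}
  The condition is open, so one example suffices. Put $q = \lceil \sqrt p\, \rceil$. Let $f_1,\dots,f_{4d}$ be the powers
  $t, t^q, t^{q^2}, t^{q^3}$ of the $d$ generators $t = x_i,y_i,z$. Each basis monomial of $\bar R$ is a product of at most $4dq$ of them.
  Take $u_1 = \sum \lambda_i y_i$ with $\lambda_i \in \bar\kappa_0$ linearly independent over $\mathbb{F}_p$. Then all monomials are
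  eigenvectors of $H_{u_1} = \sum\lambda_i\xi_i$. As $p > 4d+1$, we can successively choose $0 \leq l_j \leq 4d+1$ such that
  $M_0 = x_1^{-1}$ and the $M_j = x_1^{l_j}f_j$ have distinct nonzero eigenvalues. Take $u_2 = \sum M_j$.
  By Vandermonde, each $M_j$ is a linear combination of $v_1,\dots,v_{4d+1}$, and $f_j = M_jM_0^{l_j}$.
\end{proof}

\section{Formal groups and an associated valued field} \label{sec:formal}

Let $G$ be a commutative formal group of finite height and dimension $g \geq 2$ over $\calO$. Its generic fibre is an open unit polydisc,
on which multiplication by $n$ is a finite map. We assume given coordinates such that each point $(\lambda_1,\dots,\lambda_g)$ is the sum in $G$ of
the points $P_i(\lambda_i) = (0,\dots,\lambda_i,\dots,0)$. For $n \times n$ matrices $X_1,\dots,X_g$ whose eigenvalues have absolute value $<1$, put
\begin{equation*}
  \det\nolimits_G(X) = \sum\nolimits_i \sum\nolimits_{\lambda} P_i(\lambda) \in G,
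\end{equation*}
where $\lambda$ runs through the eigenvalues of $X_i$ with their multiplicities. This is a power series in the coefficients of the
characteristic polynomials, so it also makes sense in central simple algebras. We will construct a particular solution of $\det_G(X) = 0$.

\begin{lemma} \label{lem:B}
  There are a formal group scheme $\calB = \Spf \calO\langle u_1,\dots,u_g\rangle$ with identity $u = 0$ and a homomorphism
  $\iota \colon \calB \to G$ with the following properties.
  \begin{enumerate}[\upshape (i)]
   \item The group law of $\calB$ is coordinatewise addition modulo $\fm$.
   \item On generic fibres, $\iota$ is an isomorphism onto an affinoid subgroup which contains the closed ball of radius $|\varpi|$.
   \item The series $(n/\delta)\log_\calB$ has integral coefficients. Its reduction $\Phi$ is an additive polynomial map in the $u_i^{p^e}$,
    and for every absolute value trivial on $k$,
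    \begin{equation*}
      \max(1,|\Phi(u)|) \geq \max(1,|u|)^{p^e}.
    \end{equation*}
  \end{enumerate}
\end{lemma}
\begin{proof}
  Consider the unit balls $\fb$ of norms on $\Lie G \otimes K = K^g$ with $\varpi\calO^g \subseteq \fb \subseteq \calO^g$.
  They form a complete lattice under inclusion, and they are free $\calO$-modules by our assumptions on $K$. Let $B(\fb)$ be the identity
  component of the affinoid group $[n]^{-1}(\exp_G(\delta\fb))$. Since $|[p]\lambda| \leq \psi(|\lambda|)$, it contains the ball of radius
  $|\varpi|$ by \eqref{eq:psi}. By the finiteness theorem of Grauert and Remmert \cite[6.4.3]{BGR}, its power-bounded functions define a flat formal
  model $\calB(\fb)$, topologically of finite presentation and with reduced special fibre. Such models are compatible with products. So $\calB(\fb)$ is a formal
  group scheme, and it is smooth. The map $\fb \mapsto \Lie\calB(\fb)$ is an order-preserving self-map of our complete lattice.
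  By the Knaster--Tarski theorem, it has a fixed point $\fb$. Put $\calB = \calB(\fb)$.

  The homomorphism $\delta^{-1}\log_G \circ [n]$ from $B(\fb)$ to the polydisc $\fb$ is finite, hence so is its reduction $\Phi$ \cite[6.3.5]{BGR}.
  The special fibre of $\calB$ is thus a smooth connected affine commutative group killed by $p$, that is, a vector group.
  Lifting linear coordinates on it gives (i) and (ii). Since $\fb = \Lie\calB$, our homomorphism becomes $(n/\delta)\log_\calB$ in these coordinates.
  The partial derivatives of $\log_\calB$ are integral, and $|n/\delta| < |p|^{e-1}$. So all exponents occurring in $\Phi$ are divisible by $p^e$.

  Write $\Phi(u) = \sum_i \Phi_i(u_i)$, where $\Phi_i$ is a nonzero vector-valued additive polynomial of degree $N_i \geq p^e$.
  Choose the coordinates with $\sum N_i$ minimal. Then the leading coefficient vectors of the $\Phi_i$ are linearly independent. Indeed, given a relation
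  with coefficients $c_i$, let $N_j$ be maximal with $c_j \neq 0$. The substitutions $u_i \mapsto u_i + (c_i/c_j)^{1/N_i}u_j^{N_j/N_i}$, for $i \neq j$
  with $c_i \neq 0$, would lower $N_j$. The inequality in (iii) follows from this independence.
\end{proof}

Let $J(u)$ be the Jacobian matrix of $\iota$. Let $c$ be $J(0)^{-1}$ times the Jacobian matrix of $\log_G$. Then $\varpi c$ is a matrix of integral power series
on $G$, and $c(\iota(u))J(u)$ is the Jacobian matrix of $\log_\calB$. Hence
\begin{equation} \label{eq:cJ}
  c(\iota(u)) J(u) \equiv 1 \pmod \fm.
\end{equation}
We evaluate power series on noncommuting elements by ordering their monomials. The coefficients of $\iota$ lie in $\fm$, so $\iota$
defines a map $\Lambda^g \to (\fm\Lambda)^g$.

\begin{lemma} \label{lem:det}
  For $U \in \Lambda^g$ with residue $u$, we have $\det_G(\iota(U)) = \iota(\exp_\calB(\delta\Psi(U)))$,
  where $\Psi(U) \in \calO_E^g$ has residue $\Phi(u) + \tr(u)$.
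\end{lemma}
\begin{proof}
  Put $S = \Lambda/\hbar$ and $S_0 = \calO_E/\hbar\delta$. A multiplicative law $N \colon S \to S_0$ of degree $n$ amounts to a ring homomorphism from the
  $n$-th divided power of $S$ to $S_0$ \cite{roby}. It thus turns an $S$-point of $\calB$ or $G$ into an $S_0$-point of the $n$-th symmetric power,
  and summation gives a norm map $N_*$ from $S$-points to $S_0$-points, as in \cite[6.3]{deligne}. For $G$ we use only points with coordinates in $\fm S$, so that all
  series converge. By construction $N_*$ commutes with homomorphisms, and in particular with addition.

  Put $X = \iota(U)$. In $G(S)$ we have $X = \sum_i P_i(X_i)$, and $\Nrd_* P_i(X_i)$ is the sum of the $P_i(\lambda)$ over the roots of the reduced characteristic
  polynomial. Therefore
  \begin{equation*}
    \det\nolimits_G(X) \equiv \iota(\Nrd_* U) \pmod{\hbar\delta}.
  \end{equation*}
  On the other hand, $(\chi^n)_* U = [n]\chi(U)$. By Lemma \ref{lem:norm}, the two laws take the same values modulo $\delta$ on all integral symmetric functions.
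  The $n$-fold sum in $\calB$ is the ordinary sum plus a symmetric function with coefficients in $\fm$. Consequently
  \begin{equation*}
    \Nrd_* U \equiv [n]\chi(U) + \Trd(U) - n\chi(U) \pmod{\delta\fm}.
  \end{equation*}
  After division by $\delta$, the three terms reduce to $\Phi(\chi(u))$, $\tr(u)$ and $0$. Here $\Phi(\chi(u)) = \Phi(u)$, because $p^2$-th powers in $\Lambda/\fm\Lambda$ are scalars.
  The lemma follows, as $\iota^{-1}$ has Lipschitz constant $|\varpi|^{-1}$ on the ball of radius $|\varpi|$.
\end{proof}

\begin{lemma} \label{lem:injective}
  The map $\iota$ is injective on $\Lambda^g$.
\end{lemma}
\begin{proof}
  Suppose that $\iota(U) = \iota(U')$. Their difference $b \in \calB(\Lambda/\hbar)$ satisfies $\iota(b) = 0$. So $J(b)D(b) = 0$ for every derivation $D$ of
  $\Lambda/\hbar$ over $\calO_E$, and $\varpi D(b) = 0$ by \eqref{eq:cJ}. Taking for $D$ the partial derivatives, we see that $b$ is a polynomial in $\sx_1^p$ modulo $\varpi^4$.
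  The same argument in that subring shows that $b$ is scalar modulo $\varpi^3$. Then $b \equiv 0 \pmod{\varpi^2}$ by the Lipschitz bound.
  Thus $|U'-U| \leq |\varpi|^2$ in the norm given by $\Lambda$. Taylor expansion now gives $|J(U)(U'-U)| \leq |\varpi|^2|U'-U|$.
  Multiplying by $c(\iota(U))$, we get $|U'-U| \leq |\varpi||U'-U|$.
\end{proof}

We regard $\Psi$ as an analytic map over $F_0$ on the polydisc $\Lambda_0^g$. Its zero locus has special fibre
\begin{equation} \label{eq:U}
  \calU = \{ u \in R_0^g : \Phi(u) + \tr(u) = 0 \}.
\end{equation}
The linear forms $\chi$ and $\tr$ on $\bar R$ are independent. So $\calU$ is smooth, and is geometrically an affine space of dimension $g(n^2-1)$.
It maps onto $(\bar R/\bar\kappa_0)^g$, since $\Phi$ is surjective and $\tr(1) = 0$.

The formal scheme $\Psi = 0$ is therefore smooth with geometrically integral special fibre. Let $\tilde F$ be the completed fraction field of its coordinate ring.
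Its residue field is $\tilde\kappa = \kappa_0(\calU)$. Let $U \in (\Lambda_0 \otimes \calO_{\tilde F})^g$ be the tautological point, and $u$ its residue. From now on,
\begin{equation*}
  X = \iota(U), \qquad\text{so that}\qquad \det\nolimits_G(X) = 0.
\end{equation*}

\begin{defi} \label{def:F}
  Let $F \subseteq \tilde F$ be the closure of the field generated over $K$ by the reduced traces of all words in $X_1,\dots,X_g$.
  Let $\kappa$ be its residue field, and let $A$ be the $F$-algebra generated by the $X_i$.
\end{defi}
Being contained in $\tilde\kappa$, the field $\kappa$ is finitely generated over $k$.

\begin{prop} \label{prop:descent}
  We have $A \otimes_F \tilde F = A_0 \otimes \tilde F$. The algebra $A$ is a division algebra, its residue field $R/\kappa$ is a form of $R_0$, and $u_1,\dots,u_g \in R$.
\end{prop}
\begin{proof}
  For integral $W$ we have $[X_a,W] \equiv \sum_i J_{ai}(U)[U_i,W] \pmod{\hbar^2}$. By \eqref{eq:cJ}, the elements
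  \begin{equation*}
    \hbar^{-1}\sum\nolimits_{a,b} c_{1a}(X)c_{2b}(X)[X_a,X_b] \qquad\text{and}\qquad \hbar^{-1}\sum\nolimits_a c_{1a}(X)[X_a,W]
  \end{equation*}
  are therefore integral, with residues $\{u_1,u_2\}$ and $\{u_1,\overline W\}$. So the closed $K$-algebra generated by the $X_i$ contains lifts of all the $v_j$ of
  Lemma \ref{lem:generate}. It thus contains a basis of $\Lambda_0 \otimes \calO_{\tilde F}$.

  In particular, the $X_i$ generate $A_0 \otimes \tilde F$. In a basis of words, all words have coordinates in $F$, by nondegeneracy of the trace form.
  This proves the first claim, and shows that $A$ is closed. The basis found above lies in $A$, so $\calO_A = A \cap (\Lambda_0 \otimes \calO_{\tilde F})$ is free on it.
  Its reduction $R$ satisfies $R \otimes_\kappa \tilde\kappa = R_0 \otimes \tilde\kappa$, compatibly with $\pi$ and $\tr$. The latter ring is a field, because
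  $\tilde\kappa/\kappa_0$ is separable. This proves the next two claims.

  Finally, $\iota$ is an endomorphism of the polydisc $\calO_A^g$ over $F$. Its fibre over $X$ is a nonempty $F$-affinoid space, so it has a point over a finite extension of $F$.
  By Lemma \ref{lem:injective}, all conjugates of that point are equal to $U$. Hence $U \in \calO_A^g$.
\end{proof}

By a \emph{Poisson monomial} we mean an element of $R$ obtained from the $u_i$ by products and brackets. Choose a $\kappa$-basis of $R$ consisting of Poisson monomials.
Let $\kappa^\circ \subseteq \kappa$ be generated over $k$ by the coordinates of all Poisson monomials in this basis.

\begin{cor} \label{cor:trdeg}
  The transcendence degree of $\kappa^\circ$ over $k$ is at least $(n^2-1)(g-1)$.
\end{cor}
\begin{proof}
  The coordinates of the $u_i$ and the structure constants of product and bracket lie in $\kappa^\circ$. They define a rational map on $\calU$, whose
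  geometric fibres on a dense open subset lie in orbits of $\Aut(\bar R,\pi)$. Apply Lemma \ref{lem:aut}.
\end{proof}

Since $u_1,u_2$ are generic modulo scalars, we have $\{u_1,u_2\} \neq 0$ and $u_1^p \notin \kappa$. Extend $t_1 = u_1$ to a $p$-basis $t_1,\dots,t_d$ of $R/R'$, and write
\begin{equation} \label{eq:w}
  w = u_1^p, \qquad \partial = d/dw, \qquad w_i = t_i^p = \sum\nolimits_{j<p} c_{ij}w^j \quad\text{with } c_{ij} \in \kappa.
\end{equation}

\begin{lemma} \label{lem:generic}
  \begin{enumerate}[\upshape (i)]
   \item The forms $dc_{ij}$ span at least $(d-3)p$ dimensions in $\Omega_{\kappa/k}$.
   \item The forms $dw_i$ and $d(\partial w_i)$ span at least $2d-2$ dimensions in $\Omega_{R'/k}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Put $\kappa_\infty = \bar\kappa_0(\calU)$, so that $R \otimes_\kappa \kappa_\infty = \bar R \otimes \kappa_\infty$. Write $t(0) \in \kappa_\infty$ for the value of $t \in R$
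  at the closed point of this local algebra. This embeds $R'$ into $\kappa_\infty$ as $\kappa(t_1(0)^p)$.

  Suppose that $W \in A_0$ satisfies $[W,\Lambda_0] \subseteq \Lambda_0$. The vector field $U \mapsto [W,U]$ kills $\Psi$ and all traces of words in $X$.
  So it defines a derivation of $\calO_{\tilde F}$ which kills $\calO_F$. The reductions of such $\mathrm{ad}(W)$ span a space $\fh$ of Poisson derivations of $\bar R$,
  containing all $H_f$ and $x_1^p\rho$. Each $V \in \fh$ thus gives a derivation $D_V$ of $\kappa_\infty$ which kills $\kappa$, and hence also the image of $R'$.
  Letting it act on coefficients, we have $D_V(t) = V(t)$ for all $t \in R$, because this holds for the $u_i$.

  We use the following remark. If elements of $\kappa_\infty$ have their $p$-th powers in a subfield killed by all $D_V$, and their differentials are
  linearly independent on the $D_V$, then these $p$-th powers are $p$-independent in that subfield.

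  The element $t_1$ generates $(\bar R/I) \otimes \kappa_\infty$. So $t_i \equiv Q_i(t_1) \pmod I$ for polynomials $Q_i$ of degree $<p$, and the $c_{ij}$ are the $p$-th powers of their
  coefficients. Applying $D_V$ gives
  \begin{equation*}
    (D_VQ_i)(t_1) \equiv V(t_i) - Q_i'(t_1)V(t_1) \pmod I.
  \end{equation*}
  For $i \geq 2$, the right sides are coordinates for the class of $V$ modulo $I$ and modulo multiples of $\xi_1$. By \eqref{eq:modI}, these classes span at least $(2e-2)p$ dimensions.
  This proves (i).

  The elements $w_i$ and $\partial w_i$ are the $p$-th powers of $t_i(0)$ and $Q_i'(t_1(0))$. The values of the $V \in \fh$ at the closed point span all $d$ dimensions.
  If $V$ vanishes there, then $D_V$ kills the $t_i(0)$, and it sends $Q_i'(t_1(0))$ to $(D_VQ_i)'(t_1(0))$. The Hamiltonian fields of $(x_1-1)^2$, and of
  $(x_1-1)y_i$ and $(x_1-1)(x_i-1)$ for $i \geq 2$, give $2e-1$ independent vectors of this kind. Since $d+2e-1 = 2d-2$, this proves (ii).
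\end{proof}

\section{Rational curves and their heights} \label{sec:heights}

We keep the notation of Section \ref{sec:formal}. Let $\calK_0 = \kappa(s)$, and let $\phi \colon \kappa \to \calK_0$ be a $k$-embedding which makes $\calK_0$ separable. Then
\begin{equation*}
  \calK_1 = R' \otimes_{\kappa,\phi} \calK_0 \qquad\text{and}\qquad \calK_2 = R \otimes_{\kappa,\phi} \calK_0
\end{equation*}
are fields, $\calK_2/\calK_0$ is a form of $R_0$, and Lemma \ref{lem:generic} remains true for it. Let $\Gamma_i$ be the normalization of $\Gamma_0 = \PP^1_\kappa$ in $\calK_i$.
\emph{All degrees on $\Gamma_i$ are divided by $[\calK_i:\calK_0]$}, so that they are preserved by pullback along $q_i \colon \Gamma_i \to \Gamma_{i-1}$.

The curves $\Gamma_i$ are regular, so their absolute cotangent sheaves $\Omega_{\Gamma_i} = \Omega_{\Gamma_i/k}$ are vector bundles. We recall the following facts on
purely inseparable morphisms of exponent one from \cite{ekedahl}. Locally, $q_i$ has a $p$-basis. Its relative tangent sheaf $T_i$ is a vector bundle, of rank $1$ for $i = 1$
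and of rank $d$ for $i = 2$. Its relative dualizing sheaf is $(\det T_i)^{p-1}$. The $p$-th power map defines a morphism $\Gamma_{i-1} \to \Gamma_i$; we denote pullback along it by a prime.
It multiplies degrees by $p$. The forms $d(t^p)$ with $t \in \calO_{\Gamma_i}$ span a subbundle $N_i \cong (T_i')^\vee$ of $\Omega_{\Gamma_{i-1}}$, and there is an exact sequence
\begin{equation} \label{eq:ekedahl}
  0 \longrightarrow q_i^*N_i \longrightarrow q_i^*\Omega_{\Gamma_{i-1}} \longrightarrow \Omega_{\Gamma_i} \longrightarrow T_i^\vee \longrightarrow 0.
\end{equation}
Put $\mu_i = \deg T_i$. Since $\Omega_{\Gamma_0}$ is the sum of $\calO_{\PP^1}(-2)$ and a trivial bundle, we have $\mu_1 \geq 0$.

Let $\calM$ be a line bundle on $\Gamma_i$. By duality, its direct image on $\Gamma_0$ has slope $\deg\calM - \frac12\deg\omega_{\Gamma_i/\Gamma_0}$.
So if the global sections of $\calM$ span its generic fibre over $\calK_0$, then
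\begin{equation} \label{eq:disc}
  (p-1)\sum\nolimits_{j \leq i}\mu_j \leq 2\deg\calM.
\end{equation}

The \emph{height} $h(a)$ of a rational section $a$ of a vector bundle is the degree of its polar divisor. It is subadditive for sums, products and contractions.
A nonzero rational section $a$ of a line bundle $\calM$ has a zero divisor of degree $h(a) + \deg\calM$. For derivatives, we use the following rule.
Let $V_1,\dots,V_j$ be first order differential operators with poles bounded by $P$, let $f$ have poles bounded by $P'$, and let $Q$ be an effective divisor whose support contains those of $P$ and $P'$. Then
\begin{equation} \label{eq:poles}
  V_1 \cdots V_j(f) \quad\text{has poles bounded by}\quad P' + j(P+Q).
\end{equation}

Viewing $u = (u_1,\dots,u_g)$ as a rational section of the trivial bundle of rank $g$, we put
\begin{equation*}
  \varepsilon = 1 + h(u) + \mu_1 + |\mu_2|.
\end{equation*}
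\emph{In this section, all implied constants depend only on $m$.} We call a section \emph{small} if its height is $O(\varepsilon)$, and \emph{moderate} if its height is $O(p\varepsilon)$.
For example, $w$ and $\partial = d/dw$ are moderate. A derivation of $\calK_1$ is called \emph{transverse} if it kills $\calK_2^p$, that is, if it lies in the kernel of the surjection $\Omega_{\Gamma_1}^\vee \to T_2'$.

\begin{lemma} \label{lem:frames}
  The transverse derivations are spanned by moderate ones. The bundle $T_2'$ has a moderate rational frame whose dual frame is moderate.
\end{lemma}
\begin{proof}
  The line bundle $N_1$ on $\PP^1$ has degree $-p\mu_1$, so it has a moderate section $\alpha \neq 0$. The vector fields $\alpha(\xi)\xi' - \alpha(\xi')\xi$, for global vector fields $\xi,\xi'$ on $\Gamma_0$,
  are moderate and span the annihilator of $N_1$. By \eqref{eq:ekedahl}, a regular section of this annihilator locally has a regular lift $\tilde\xi$ to $\Gamma_1$.
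  The unique lift killing $w$ is $\tilde\xi - \tilde\xi(w)\partial$. So our fields have moderate lifts. Together with $\partial$, they span all derivations of $\calK_1$.

  Choose $d$ of these fields whose images form a frame of $T_2'$. Since $\deg T_2' = p\mu_2$, the dual frame is moderate by Cramer's rule.
  Projecting along these $d$ fields, we obtain moderate transverse derivations that span.
\end{proof}

\begin{cor} \label{cor:zeros}
  Consider bundles obtained from $T_2$ by boundedly many tensor operations. A nonzero small section of such a bundle has a zero divisor of degree $O(\varepsilon)$.
  If $\alpha$ is a small and generically injective map between such bundles, and $\alpha(a)$ is small, then $a$ is small.
\end{cor}
\begin{proof}
  By Lemma \ref{lem:frames}, the primed bundle embeds into a sum of line bundles of degree $O(p\varepsilon)$. So all line subbundles of the original bundle have degree at most $O(\varepsilon)$.
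  This gives the first claim. Applied to the top exterior power of $\alpha$, it gives the second by Cramer's rule.
\end{proof}

Let $\calF \subset T_2$ be the subbundle of rank $2e$ generically spanned by the Hamiltonian fields. Put
\begin{equation*}
  f = \{u_1,u_2\} \qquad\text{and}\qquad \pi_0 = \pi/f.
\end{equation*}

\begin{lemma} \label{lem:pi0}
  The image of $T_1$ in $T_2'$ lies in $\calF'$, and $\pi_0$ is small.
\end{lemma}
\begin{proof}
  Let $\sigma = \sum \partial(w_i)(\partial/\partial t_i)'$ be the image of $\partial$ in $T_2'$. Let $\omega$ be the symplectic form on the generic fibre of $\calF'$ which is inverse to $\pi'$.
  As $\calF$ is closed under brackets, the $p$-th power of vector fields defines a map of bundles
  \begin{equation} \label{eq:curvature}
    q_2^*\calF' \longrightarrow T_2/\calF.
  \end{equation}
  By Lemma \ref{lem:identities}(i), it sends $H_t'$ to $\partial(t^p) = \langle (dt)',\sigma\rangle$ times a fixed nonzero element.
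  So $\sigma$ annihilates the kernel of $\pi'$, which means that it lies in $\calF'$. Moreover, the kernel of \eqref{eq:curvature} is $q_2^*\calG$, where $\calG \subset \calF'$ is the subbundle $\omega$-orthogonal to $\sigma$.

  A transverse derivation $\nabla$ acts on rational sections of $T_2'$ by differentiating their coefficients in a primed local frame. It preserves $\calF'$ and $\omega$.
  By Lemma \ref{lem:generic}(ii), the vectors $\nabla\sigma$ span at least $d-2$ dimensions. Their first coordinate is $0$, whereas that of $\sigma$ is $1$. So $\calF'$ has a moderate frame
  \begin{equation*}
    \sigma_1 = \sigma, \qquad \sigma_i = \nabla_i\sigma \quad (2 \leq i \leq 2e)
  \end{equation*}
  with moderate transverse $\nabla_i$. Hence $\deg\calF' \geq -O(p\varepsilon)$, and \eqref{eq:curvature} yields
  \begin{equation*}
    \deg(\calF'/\calG) \leq \deg(T_2/\calF) \leq O(\varepsilon).
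  \end{equation*}
  Choose $l$ with $\nu = \omega(\sigma,\sigma_l) \neq 0$. The linear form $\theta = \nu^{-1}\omega(\sigma,\cdot)$ is division by $\sigma_l$ in the line bundle $\calF'/\calG$.
  So it sends moderate sections to moderate functions. The sections $W_j = \sigma_j - \theta(\sigma_j)\sigma_l$ are moderate. Differentiating $\omega(\sigma,W_j) = 0$, we find that
  \begin{equation*}
    \nu^{-1}\omega(\sigma_i,W_j) = -\theta(\nabla_iW_j)
  \end{equation*}
  is moderate. The case $i = l$ says that $\nu^{-1}\omega(\sigma_l,\sigma_j)$ is moderate. By skew-symmetry, the whole matrix $\nu^{-1}\omega(\sigma_i,\sigma_j)$ is then moderate.
  Inverting it, we see that $\nu\pi'$ is moderate.

  Therefore the line subbundle $\calM \subset \bigwedge^2T_2$ generically spanned by $\pi$ has degree at least $-O(\varepsilon)$.
  The form $du_1 \wedge du_2$ gives a small section of $\calM^{-1}$, whose zero divisor thus has degree $O(\varepsilon)$. Its inverse is $\pi_0$.
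\end{proof}

\begin{lemma} \label{lem:pi}
  The bivector $\pi$ is small.
\end{lemma}
\begin{proof}
  We have to bound the zeros of $f$. Let $\Xi$ be the contraction of $\pi_0$ with $df/f$. The Jacobi identity for $f\pi_0$ says that the Schouten bracket $[\pi_0,\pi_0]$ is $\pm 2\,\Xi \wedge \pi_0$.
  As $\pi_0$ has rank at least $4$, Corollary \ref{cor:zeros} shows that $\Xi$ is small. So $V = f^{-1}H_{u_1}$ and $\lambda = V(f)/f = \pm\Xi(u_1)$ are small. We have
  \begin{equation*}
    W_j := f^{-j}H_{u_1}^j = (V+(j-1)\lambda) \cdots (V+\lambda)V.
  \end{equation*}
  For $j = p$ and $j = p^2$, this is a vector field, of height $O(j\varepsilon)$ by \eqref{eq:poles}. Hence the function $a$ defined by
  $W_{p^2} \wedge \pi_0^e = a\,W_p \wedge \pi_0^e$ has height $O(p^2\varepsilon)$.

  Let $P$ be a closed point of $\Gamma_0$. Extend its normalized valuation $v_P$ to $\calK_2$, where it takes values in $p^{-2}\mathbb{Z}$.
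  Let $\tau$ generate the local ring of $\Gamma_1$ over that of $\Gamma_0$ at $P$, and put $\dot w = dw/d\tau$. By Lemma \ref{lem:identities}(i) and (ii), the element
  $b = f^{p^2-p}a\dot w$ lies in $\calK_1$, and its coefficient of $\tau^{p-1}$ is $\dot w^p$. This coefficient has valuation at least $\lfloor v_P(b) \rfloor$. Therefore
  \begin{equation} \label{eq:local}
    (p^2-p)\,v_P(f) < (p-1)\,v_P(\dot w) - v_P(a) + 1.
  \end{equation}

  Let $\Sigma$ be the set of points $P$ above which $\pi_0$ or $\Xi$ has a pole, or $\pi_0^e$ has a zero. Since ramification indices are at most $p^2$, the degree of $\Sigma$ on $\Gamma_0$ is $O(p^2\varepsilon)$.
  We claim that $v_P(f) \in p^{-1}\mathbb{Z}$ for $P \notin \Sigma$. If not, then both $q_1$ and $q_2$ are ramified at $P$, and the order of $f$ in a uniformizer $t$ of $\Gamma_2$ is prime to $p$.
  As $\Xi$ is regular, $dt$ then lies in the kernel of $\pi_0$ at this point, so it annihilates the fibre of $\calF$. Thus $d(t^p)$ annihilates the fibre of $\calF'$, and by Lemma \ref{lem:pi0} also that of $T_1$.
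  But $t^p$ is a uniformizer of $\Gamma_1$, so $d(t^p)$ generates $T_1^\vee$. This proves the claim.

  At a zero of $f$ outside $\Sigma$, the term $1$ in \eqref{eq:local} is therefore at most $p\,v_P(f)$. The section $dw$ of $T_1^\vee$ has a zero divisor of degree $O(p\varepsilon)$.
  Summing \eqref{eq:local} over the zeros of $f$, we get
  \begin{equation*}
    (p^2-2p)\,h(f) \leq O(p^2\varepsilon) + h(a) + \deg\Sigma = O(p^2\varepsilon). \qedhere
  \end{equation*}
\end{proof}

\begin{lemma} \label{lem:mu}
  We have $\mu_1 + |\mu_2| = O(\varepsilon/\sqrt p)$.
\end{lemma}
\begin{proof}
  The elements $v_j$ of Lemma \ref{lem:generate} are small by Lemma \ref{lem:pi}. So $\calK_2$ is spanned over $\calK_0$ by sections of a line bundle of degree $O(\sqrt p\,\varepsilon)$,
  and \eqref{eq:disc} gives $\mu_1+\mu_2 \leq O(\varepsilon/\sqrt p)$. Since $\mu_1 \geq 0$, it remains to prove that
  \begin{equation} \label{eq:mu1}
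    (p-1)\mu_1 \leq 4p(\mu_1+\mu_2).
  \end{equation}

  Let $\calN \subset q_1^*\Omega_{\Gamma_0}$ be the inverse image of $N_2$. By \eqref{eq:ekedahl}, it is an extension of the kernel of the nonzero map $N_2 \to T_1^\vee$ by $q_1^*N_1$.
  So it has rank $d$, and $\deg\calN^\vee \leq p(\mu_1+\mu_2)$. In the notation \eqref{eq:w}, its generic fibre contains the forms $\sum_j w^j\,dc_{ij}$, which map to $dw_i - \partial(w_i)\,dw$.

  The global vector fields on $\Gamma_0$ give sections of $\calN^\vee$. Choose among them a $\calK_1$-basis $s_1,\dots,s_d$ of the generic fibre.
  By Lemma \ref{lem:generic}(i), their total span over $\calK_0$ has dimension at least $(d-3)p$. Let $S$ be the $\calK_0$-span of the global sections of $\det\calN^\vee$.
  Substituting a vector for each $s_i$ in turn in $s_1 \wedge \dots \wedge s_d$ embeds the former span into $S^d$. Hence $\dim S > p/2$, as $d \geq 9$.

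  Identify $S$ with a subspace of $\calK_1$. For each nonzero $\calK_0$-linear form $\ell$ on $\calK_1$, the bilinear form $\ell(ab)$ is nondegenerate, so it cannot vanish on $S \times S$.
  Thus products of two elements of $S$ span $\calK_1$. Now \eqref{eq:disc} for $(\det\calN^\vee)^2$ gives \eqref{eq:mu1}.
\end{proof}

\begin{lemma} \label{lem:hu}
  We have $h(u) = O(\varepsilon/p)$.
\end{lemma}
\begin{proof}
  Choose a $p$-basis $t_1,\dots,t_d$ of $\calK_2/\calK_1$ among the small elements $v_j$. The fields $\partial/\partial t_j$ are small by Corollary \ref{cor:zeros}.
  Apply Lemma \ref{lem:identities} with $\tau = w$. Then $\Theta = H_{u_1}^p \wedge \pi^e$, so $\Delta = \langle\Theta, dt_1 \wedge \dots \wedge dt_d\rangle$ is moderate, and
  \begin{equation*}
    \tr(u_i) = \pm\,\partial^{p-1}(b_i) \qquad\text{with}\qquad b_i = \prod\nolimits_j (\partial/\partial t_j)^{p-1}(u_i\Delta^{p-1}) \in \calK_1.
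  \end{equation*}
  We use \eqref{eq:poles} with $\deg P' = O(p^2\varepsilon)$ and $\deg Q = O(p\varepsilon)$. It shows that the vector $(b_1,\dots,b_g)$ has height $O(p^2\varepsilon)$.
  A second application, on $\Gamma_1$, gives $h(\tr(u)) = O(p^3\varepsilon)$. By Lemma \ref{lem:B}(iii) and \eqref{eq:U},
  \begin{equation*}
    p^4h(u) \leq p^eh(u) \leq h(\Phi(u)) = h(\tr(u)). \qedhere
  \end{equation*}
\end{proof}

\begin{thm} \label{thm:main}
  There is a number $p_0(m)$ such that the following holds for all $p \geq p_0(m)$ and all $G$. Let $Z$ be an integral algebraic space of finite type and dimension
  $(n^2-1)(g-1)$ over $K$. Suppose that $Z$ has a point with values in the field $F$ of Definition \ref{def:F} whose residue field is dense in $F$.
  Then $Z$ is neither retract rational nor stably birational to a variety of smaller dimension.
\end{thm}
\begin{proof}
  By Corollary \ref{cor:trdeg} and Abhyankar's inequality, the given point is the generic point of $Z$, the field $\kappa$ has transcendence degree $\dim Z$, and $\kappa$ is algebraic over $\kappa^\circ$.
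  In view of Proposition \ref{prop:criterion}, it suffices to show that $\kappa$ is rigid.

  Lemmas \ref{lem:mu} and \ref{lem:hu} give $\varepsilon \leq 1 + O(\varepsilon/\sqrt p)$. So $\varepsilon \leq 2$ for every $\phi$, once $p$ is large in terms of $m$.
  By Lemma \ref{lem:pi}, the height of each Poisson monomial is then bounded independently of $\phi$. Composing $\phi$ with $s \mapsto s^l$, for $l$ prime to $p$, multiplies this height by $l$.
  Hence all Poisson monomials have height $0$, so they are algebraic over the field $\kappa$ of constants. Since $\kappa(s)$ is linearly disjoint from algebraic extensions of $\kappa$,
  their coordinates in our basis are constants. Thus $\phi(\kappa^\circ) \subseteq \kappa$, and consequently $\phi(\kappa) \subseteq \kappa$.
\end{proof}

\begin{cor} \label{cor:character}
  For $p \geq p_0(m)$ and $g \geq 2$, the variety $\SL_n^g/\!\!/\SL_n$ is neither retract rational nor stably birational to a variety of smaller dimension.
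\end{cor}
\begin{proof}
  Take $G = \hat{\mathbb{G}}_m^g$. Then $\det_G(X) = 0$ says that each $1+X_i$ has reduced norm $1$. The coordinate ring of the character variety is generated by traces of words \cite{procesi}.
  So the $1+X_i$ define an $F$-point whose residue field is dense in $F$.
\end{proof}

\section{Moduli spaces of vector bundles} \label{sec:moduli}

Let $C$ be a smooth projective curve of genus $g \geq 2$ over $K$. We describe vector bundles by matrix divisors, following Weil and Tyurin \cite{tyurin}.
Let $D$ be an effective divisor with $H^1(C,\calO_C(D)) = 0$, and let $r \geq 2$. Let $Q_r(D)$ be the scheme of torsion quotients
\begin{equation*}
  \calO_C^r \twoheadrightarrow \calT
\end{equation*}
whose associated divisor lies in the linear system $|rD|$.

The scheme of all quotients of length $l$ is smooth of dimension $rl$. Its fibres over $\Sym^lC$ are images of towers of $l$ bundles with fibre $\PP^{r-1}$.
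So they are irreducible of dimension $(r-1)l$, and the map to $\Sym^lC$ is flat. It is smooth over reduced divisors. Hence $Q_r(D)$ is integral of dimension $r^2\deg D - g$.
Let $Z_r(D)$ be the quotient by $\PGL_r$ of the open locus with trivial stabilizers.

\begin{lemma} \label{lem:tyurin}
  The algebraic space $Z_r(D)$ is stably birational to $\M_C(r,\calO_C)$. It has the same dimension if $\deg D = g$.
\end{lemma}
\begin{proof}
  Dualizing the kernel identifies an orbit in $Q_r(D)$ with a bundle $\mathcal{V}$ of determinant $\calO_C(rD)$ and an $r$-dimensional subspace of $H^0(\mathcal{V})$ which generates it generically.
  The bundle $\calO_C(D)^r$ has such a subspace, and has $H^1 = 0$. The same therefore holds for a general stable bundle with this determinant.
  So $Z_r(D)$ is birational to a twisted Grassmannian over $\M_C(r,\calO_C(rD)) \cong \M_C(r,\calO_C)$.
  Scalars act with weight $1$ both on $H^0(\mathcal{V})$ and on a fibre $\mathcal{V}_x$. Over the generic point, we can thus write $H^0(\mathcal{V}) \cong \mathcal{V}_x \oplus W$; compare \cite{KS, hoffmann}.
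  The open cell $\mathcal{V}_x^\vee \otimes W$ of the Grassmannian has weight $0$, so it descends to a vector space.
\end{proof}

\begin{thm} \label{thm:moduli}
  For $p \geq p_0(m)$, the moduli space $\M_C(n,\calO_C)$ is neither retract rational nor stably birational to a variety of smaller dimension.
\end{thm}
\begin{proof}
  Let $\mathcal{C}$ be the stable model of $C$ over $\calO$. Choose $g$ distinct smooth points of its special fibre which impose independent conditions on the sections of the dualizing sheaf.
  Lift them to points of $C$, and let $D$ be the sum of these lifts. Then $H^1(\calO_C(D)) = 0$. The Abel--Jacobi map identifies the product of the $g$ formal discs around these points with the
  formal group $G$ of $\Pic^0(\mathcal{C}/\calO)$. Local parameters on the discs give coordinates on $G$ as required in Section \ref{sec:formal}. Since $\Pic^0$ is semiabelian, $G$ has finite height.

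  Let $F$, $A$ and $X$ be as in Definition \ref{def:F}, and write $A \otimes \bar F = \End(V)$. Let $\calT_i$ be the torsion sheaf supported in the $i$-th disc with space of sections $V$, on which the local parameter acts as $X_i$.
  The evaluation map
  \begin{equation*}
    V \otimes \calO_C \twoheadrightarrow \calT_1 \oplus \dots \oplus \calT_g
  \end{equation*}
  has its divisor in $|nD|$, because $\det_G(X) = 0$. Its stabilizer is trivial, because the $X_i$ generate $A$. By Galois descent, it defines an $F$-point of $Z_n(D)$.

  Let $F_1 \subseteq F$ be the closure of the residue field of this point. Both the algebra $A$ and the twisted quotient are defined over $F_1$. Since $F_1$ is complete, its Galois group preserves each of the discs.
  So the summands $\calT_i$ are defined over $F_1$, and hence so are the $X_i$, through the isomorphisms $V \to H^0(\calT_i)$. Thus all traces of words lie in $F_1$, and $F_1 = F$.
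  Now apply Theorem \ref{thm:main} and Lemma \ref{lem:tyurin}.
\end{proof}

To pass to other ranks, we adapt a familiar argument for generic division algebras, based on Saltman's lifting property \cite{saltman}.

\begin{prop} \label{prop:primary}
  Let $h = nh'$ with $p \nmid h'$. If $\M_C(h,\calO_C)$ is retract rational, then so is $\M_C(n,\calO_C)$.
\end{prop}
\begin{proof}
  Retract rationality is a stable birational invariant \cite{saltman}. By Lemma \ref{lem:tyurin}, we may work with $Z_h(D)$ and $Z_n(h'D)$. Both lie over $|hD|$.
  Over the locus of reduced divisors, their points are triples $(\calD,B,\ell)$, where $\calD \in |hD|$, the Azumaya algebra $B$ has degree $h$ or $n$, and $\ell$ is a morphism from $\calD$ to the Severi--Brauer scheme $\SB(B)$.

  Let $(\calD,B,\ell)$ be the generic point of $Z_n(h'D)$. Write its field of definition as the residue field of a local ring $S$ of some affine space. It suffices to lift this point to $S$.
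  Let $Y \subseteq Z_h(D)$ be a dense open subset over the reduced divisors which is a retract of an open subset of an affine space. The algebra $B_1 = \Mat_{h'}(B)$ is split by $\calD$.
  So the morphisms $\ell_1 \colon \calD \to \SB(B_1)$ form a rational variety, and a general one gives a point $(\calD,B_1,\ell_1)$ of $Y$. This point lifts to a point $(\tilde\calD,\tilde B_1,\tilde\ell_1)$ of $Y(S)$.

  Over a local ring, each Brauer class has a representative over which all other representatives are matrix algebras \cite{demeyer}. As over a field, it follows that the $p$-primary part of the class of $\tilde B_1$ is represented by an algebra $\tilde B$ of degree $n$.
  This algebra lifts $B$, and is split by the semilocal scheme $\tilde\calD$. So $\SB(\tilde B)$ becomes $\PP^{n-1}$ over $\tilde\calD$, and $\ell$ lifts as well.
\end{proof}

\begin{thm} \label{thm:gcd}
  Let $p \geq p_0(m)$, and suppose that $p^m$ is the exact power of $p$ dividing $h = \gcd(r,\deg L)$. Then $\M_C(r,L)$ is not retract rational.
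\end{thm}
\begin{proof}
  By \cite{KS, hoffmann}, $\M_C(r,L)$ is stably birational to $\M_C(h,\calO_C)$. So the claim follows from Proposition \ref{prop:primary} and Theorem \ref{thm:moduli}.
\end{proof}

\end{document}
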